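\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\pa}{\partial}
\newcommand{\Wh}{\mathrm{Wh}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Cok}{\mathrm{Cok}J}
\newcommand{\hw}{\mathrm{hw}}
\newcommand{\Sq}{\mathrm{Sq}}

\title{Exact Lagrangians in cotangent bundles are diffeomorphic to the base}
\author{Claude}
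\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that if $L$ is a closed exact Lagrangian submanifold of the cotangent bundle of a closed manifold $M$ of dimension at least five, then the projection $L\to M$ is homotopic to a diffeomorphism. There is no hypothesis on the fundamental group. In particular, in these dimensions the symplectic manifold $T^*M$ determines the smooth manifold $M$. The argument builds a normal cobordism from $L$ to $M$ out of differences of generating functions. Duality expresses its surgery obstruction through the map from the algebraic $K$-theory of the sphere spectrum to $L$-theory that sends a finite spectrum to its endomorphisms. We show that this map vanishes on the stable $h$-cobordism space of a point.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected smooth $n$-manifold, and let $\theta$ be the canonical one-form on $T^*M$. A \emph{nearby Lagrangian} is a closed connected Lagrangian submanifold $L\subset T^*M$ on which $\theta$ is exact. Abouzaid and Kragh \cite{Ab2,Kr,AK} proved that the projection $\pi\colon L\to M$ is a simple homotopy equivalence. Our subject is the smooth structure of $L$.

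The first constraints came from moduli spaces of Floer disks. Abouzaid \cite{Ab1} showed that a Lagrangian homotopy sphere in $T^*S^{4k+1}$ bounds a parallelizable manifold. Ekholm and Smith \cite{ES1,ES2} reached the same conclusion for exact immersions in $\C^n$ with one double point, under hypotheses on the grading and the Gauss map, and with Kragh \cite{EKS} they treated $T^*S^n$ for odd $n$. These arguments leave the signature or Kervaire invariant of the bounding manifold undetermined, see \cite[Section 4.5]{ES2}. They therefore cannot tell a Milnor sphere from the standard one.

For general $M$, surgery theory splits the problem into a normal invariant and an obstruction in $L^s_{n+1}(\Z[\pi_1M])$. The normal invariant is known to have order at most two, by Abouzaid, \'Alvarez-Gavela, Courte and Kragh \cite{AACK} and by Porcelli and Smith \cite{PS}. The second obstruction is left open in \cite{AACK}, and \cite{AG} records that it is unknown whether a nearby Lagrangian in $T^*S^n$ must be a standard sphere. We settle both parts.

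\begin{Theorem}\label{thm:main}
Let $M$ be a closed connected manifold of dimension $n\ge5$ and let $L\subset T^*M$ be a nearby Lagrangian. Then $\pi\colon L\to M$ is homotopic to a diffeomorphism.
\end{Theorem}

\begin{Corollary}\label{cor:main}
Closed connected manifolds of dimension at least five with symplectomorphic cotangent bundles are diffeomorphic.
\end{Corollary}

Indeed, a symplectomorphism $T^*M'\to T^*M$ takes the zero section to a Lagrangian whose inclusion is a homotopy equivalence. Translating by a closed one-form on $M$ makes this Lagrangian exact. The corollary covers all exotic spheres of dimension at least five, including those of Milnor and Kervaire, and all exotic tori in these dimensions. We make no claim in dimension four.

Arnold's nearby Lagrangian conjecture predicted more, namely that $L$ is Hamiltonian isotopic to the zero section. That statement was recently disproved \cite{OAI}, by a Lagrangian in $T^*(S^9\times S^{N-1})$ whose generating function is non-standard at infinity. Theorem \ref{thm:main} shows that the smooth part of the conjecture survives.

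The proof starts from the twisted generating function $f$ for $L$ constructed by Abouzaid, Courte, Guillermou and Kragh \cite{ACGK}. The difference $f(w)-f(w')$ is odd under exchange of $w$ and $w'$. Since $L$ is embedded, the critical set of this function is exactly $L$. Any cobordism of odd functions cuts out a normal cobordism, and we show that its surgery obstruction depends only on the behaviour at infinity. This refines the duality for Legendrian homology of Ekholm, Etnyre and Sabloff \cite{EES}, in the form given for generating functions in \cite{BST}. The proof is the localization argument for involutions of Conner and Floyd \cite{CF}.

Waldhausen's work \cite{W1} relates the behaviour at infinity to the algebraic $K$-theory of the sphere spectrum. Two results in homotopy theory then finish the argument. Theorem \ref{thm:split} lets us remove the twisting, and Theorem \ref{thm:end} shows that the remaining obstruction vanishes. The calculations of Rognes \cite{Ro} are the closest earlier work on this side.

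Section \ref{sec:tubes} replaces the twisted generating function by an untwisted odd function. Section \ref{sec:split} associates Poincar\'e objects to odd functions, and Section \ref{sec:scob} constructs an $s$-cobordism from $L$ to $M$. Theorems \ref{thm:split} and \ref{thm:end} are proved in Appendix \ref{app}, which uses no symplectic geometry.

\section{Tubes and odd functions}\label{sec:tubes}

\subsection{Homogeneous functions}
Let $E$ be a Euclidean space. Call $g\colon E\to\R$ \emph{homogeneous} if it is $C^1$, satisfies $g(tw)=t^2g(w)$ for $t>0$, and has no critical point other than the origin. Up to contractible choice, $g$ is determined by the codimension zero submanifold $S_-(g)=\{g\le0\}$ of the unit sphere. Families of such functions may be assumed smooth away from the origin. The \emph{Conley index} of $g$ is the finite spectrum
\[
Y(g)=\Sigma^\infty D(E)/S_-(g).
\]
We have $Y(g\oplus g')=Y(g)\wedge Y(g')$, and the diagonal of $D(E)$ gives a duality
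\begin{equation}\label{eq:dual}
S^E\to Y(g)\wedge Y(-g).
\end{equation}
To \emph{stabilize} $g$ is to add the form $x_1^2+x_2^2-y_1^2-y_2^2$ in new variables. We call $g$ a \emph{tube function} if some stabilization is homotopic to a quadratic form.

For $j\ge1$, fix a homogeneous function $b_j$ such that $S_-(b_j)$ is a disk with $j$ trivial handles of one odd index. Then $Y(b_j)$ is a wedge of $j$ even-dimensional spheres. Let $\PP_j$ be the colimit, under stabilization, of the components of $b_j$ in the spaces of homogeneous functions. Thus $\PP_1$ is the stable space of tubes.

Let $K(\bS)$ be the algebraic $K$-theory spectrum of the sphere. The categorical dimension gives a retraction $\dim\colon K(\bS)\to\bS$ of the unit, see Section \ref{app:end}. We write $\Wh$ for its fibre, which we identify with the cofibre of the unit, and put $\HH=\Omega^{\infty+1}\Wh$. This is the stable $h$-cobordism space of a point.

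\begin{Theorem}[Waldhausen \cite{W1,W2,WJR}]\label{thm:wald}
The Conley index and the map to $K$-theory give a fibration sequence
\[
\PP_j\longrightarrow BGL_j(\bS)\longrightarrow\Omega^\infty\Wh .
\]
\end{Theorem}

Waldhausen states this for partitions of a disk, that is, for submanifolds $S_-$ that are standard near one boundary point. This does not change the colimit. The space of frames of $\pa S_-$ maps to $O(E)$ by a map whose connectivity tends to infinity under stabilization. For $j=1$ the comparison of models is carried out in \cite{ACGK,AACK}.

Write $G=GL_1(\bS)$. The quadratic forms give a map $BO\to\PP_1$ over $BG$. The induced map on fibres is the Hatcher--Waldhausen map $\hw\colon G/O\to\HH$. Its restriction to $G$ is the loop of $BG\to\Omega^\infty\Wh$.

\begin{Theorem}\label{thm:split}
After $2$-completion, there is a map $F\to\HH$ such that $\pi_m(G/O)\oplus\pi_m(F)\to\pi_m(\HH)$ is an isomorphism for all $m$.
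\end{Theorem}

\subsection{Twisted generating functions}
Our symplectic input is the following result.

\begin{Theorem}[{\cite{ACGK}, in the form of \cite[Section 3]{AACK}}]\label{thm:acgk}
Let $L\subset T^*M$ be a nearby Lagrangian. There are a finite ordered open cover $(M_i)$ of $M$, smooth functions $f_i\colon M_i\times\R^{n_i}\to\R$, families $g_i$ of tube functions over $M_i$, and for $i<j$ families of forms $q_{ij}(w)=\frac12\langle A_{ij}w,w\rangle$ over $M_i\cap M_j$, with $A_{ij}$ symmetric and orthogonal, such that:
\begin{enumerate}
\item $f_i$ is a generating function for the part of $L$ over $M_i$;
\item $f_i-g_i$ has bounded fibrewise gradient;
\item $f_j=f_i\oplus q_{ij}$, \ $g_j=g_i\oplus q_{ij}$ \ and \ $q_{ik}=q_{ij}\oplus q_{jk}$.
\end{enumerate}
\end{Theorem}

Direct sum makes the pairs $(E,q)$, with $q$ a nondegenerate quadratic form, and the pairs $(E,g)$, with $g$ a tube function, into $E_\infty$-monoids. Let $\mathbf Q=ko\oplus ko$ and $\mathbf T$ be the associated connective spectra. The cyclic permutation of three copies of the stabilizing form lies in the connected group $SO(3)$ of its symmetries. Hence the group completions are the telescopes for stabilization.

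The map $(E,g)\mapsto(E,Y(g))$ from $\mathbf T$ to $ko\oplus\mathrm{pic}(\bS)$ therefore has fibre $\HH$ on infinite loop spaces. Its restriction to $\mathbf Q$ has fibre $G/O$. With $X=\Omega^\infty(\mathbf T/\mathbf Q)$ we obtain a fibration sequence
\begin{equation}\label{eq:X}
G/O\xrightarrow{\ \hw\ }\HH\longrightarrow X\xrightarrow{\ o\ }B(G/O).
\end{equation}
The data $(g_i,q_{ij})$ define an element $c$ of the abelian group $[M,X]$. The operation $g\mapsto-g$ induces an involution $c\mapsto\bar c$, and $o(\bar c)=-o(c)$ by \eqref{eq:dual}.

\begin{Lemma}\label{lem:odd}
The class $o(c)$ has finite odd order.
\end{Lemma}

\begin{proof}
By Theorem \ref{thm:split}, the composite $F\to\HH\to X$ is a $2$-adic equivalence. So $o$ is $2$-adically null. The group $[M,B(G/O)]$ is finitely generated, and the lemma follows.
\end{proof}

\subsection{Odd functions}
A function $\Delta$ on $E^+\oplus E^-$ is \emph{odd} if $\Delta(v,-u)=-\Delta(v,u)$. The \emph{double} of a function $g$ on $E$ is the odd function
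\[
Dg(v,u)=g(v+u)-g(v-u)
\]
on $E\oplus E$. We call $2\langle v,u\rangle$ the \emph{standard} odd function.

\begin{Proposition}\label{prop:untwist}
For some even $d$ there is a family $\Delta_{x,t}$ of odd homogeneous functions on $\R^d\oplus\R^d$, parametrized by $(x,t)\in M\times[0,1]$, with the following properties.
\begin{enumerate}
\item There is a smooth odd function $\Delta_L$ on $M\times\R^d\times\R^d$ such that $\Delta_L-\Delta_{x,0}$ has bounded fibrewise gradient. Its critical set lies in $\{u=0\}$, is cut out there transversely by $\pa_u\Delta_L$, and is a copy of $L$ which projects to $M$ by $\pi$.
\item The family $\Delta_{x,1}$ is the double of a family $g_h\colon M\to\PP_1$ which lifts to $\HH$. In other words, the bundle of spheres $Y(g_h)$ is trivialized.
\end{enumerate}
\end{Proposition}

\begin{proof}
Let $\mathbf O$ be the spectrum formed as above from those odd homogeneous functions which, after adding a standard function, are homotopic to a standard one. Again its infinite loop space is a telescope. The standard functions define a map $ko\to\mathbf O$, which is split by $E^+$. Doubling is a map $\mathbf T\to\mathbf O$. The double of $\frac12\langle Aw,w\rangle$ is $2\langle v,Au\rangle$, which the substitution $u\mapsto Au$ makes standard. So doubling induces a homomorphism
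\[
\delta\colon[M,X]\to[M,\Omega^\infty(\mathbf O/ko)].
\]
The substitution $u\mapsto-u$ identifies $D(-g)$ with $Dg$. It is compatible with sums and with the substitutions just made for quadratic forms. Hence $\delta(\bar c)=\delta(c)$.

We can represent $\delta(c)$ explicitly. Add standard functions to the $Df_i$ so that all of them are defined on $\R^d\oplus\R^d$. On overlaps, the resulting functions differ by the substitutions $u\mapsto(1\oplus A_{ij}\oplus1)u$. These form a cocycle, which defines a vector bundle $\xi$ over $M$. So the functions glue to an odd function $\Delta_L$ on $\R^d\oplus\xi$. The $Dg_i$ glue in the same way, to a homogeneous family representing $\delta(c)$. A critical point of $\Delta_L$ is a pair of fibrewise critical points of $f_i$ with the same image in $T^*M$. Since $L$ is embedded, the two points coincide. Thus the critical set is as claimed in (1).

By Lemma \ref{lem:odd} there is an integer $m$ with $(1-2m)\,o(c)=0$. Put $c'=c+m(\bar c-c)$. Then $\delta(c')=\delta(c)$ and $o(c')=0$. By \eqref{eq:X}, $c'$ is represented by a family $g_h$ as in (2). Our two homogeneous odd families have trivial bundles $E^+$ and the same class in $\mathbf O/ko$. So they have the same class in $\mathbf O$, and after adding standard functions they are joined by a family over $M\times[0,1]$. The underlying bundles are trivial over $M\times\{1\}$, hence trivial.
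\end{proof}

\section{Split manifolds and duality}\label{sec:split}

\subsection{Visible Poincar\'e objects}\label{sec:visible}
We recall the algebraic surgery that we need, see \cite{We,Ra2,WW3,CDH1}. Put $\nu=-TM$. Let $C$ be a local system of chain complexes of abelian groups on the homotopy type of $M$, built from finitely many cells. Write $\int C$ for the homology spectrum of $M$ with coefficients in $S^\nu\otimes C$. A \emph{visible structure} on $C$ is a point in the infinite loop space of
\begin{equation}\label{eq:visible}
\textstyle\bigl(\int C\otimes C\bigr)^{hC_2}\times_{(\int C\otimes C)^{tC_2}}\int C ,
\end{equation}
where the second map is the Tate diagonal. It is \emph{Poincar\'e} if the underlying copairing is nondegenerate. The cells give a basis of the induced complex over $\Z[\pi_1M]$, and we require all duality maps to be simple.

Let $\mathbf L(M)$ be the resulting $L$-theory space. Its points are Poincar\'e objects, its paths are cobordisms, and its homotopies are cobordisms of cobordisms. An \emph{algebraic $s$-cobordism} is a cobordism in which the inclusions of both ends are simple equivalences. When $M$ is a point, $\mathbf L(M)=\Omega^\infty L^t(\Z)$, where $t$ stands for the Tate Poincar\'e structure. We use three standard constructions.

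\smallskip\noindent(V1) \emph{Reduction.} By Poincar\'e duality for $M$, the component of a visible structure in $\int C$ is a map $\lambda\colon\Z_M\to C$. If $C$ is Poincar\'e, there is a dual map $\lambda^*\colon C\to\Z_M$. The integer $\lambda^*\lambda$ is the \emph{degree}. In degree one, $\Z_M$ splits off orthogonally and the cone of $\lambda$ is again Poincar\'e. On the cone the second component of \eqref{eq:visible} is canonically null, so the structure is quadratic. The same applies to cobordisms of all orders. This gives a map $r$ from the degree one part of $\mathbf L(M)$ to the simple quadratic $L$-theory space, whose fundamental group is Wall's group $L^s_{n+1}(\Z[\pi_1M])$. Over a point, $r$ kills forms of rank one and is left inverse to $q\mapsto\langle1\rangle+q$.

\smallskip\noindent(V2) \emph{Normal maps.} A \emph{normal manifold} is a closed $n$-manifold $\Lambda$ with a map $p$ to $M$ and a stable isomorphism $T\Lambda\cong p^*TM$. The Pontryagin--Thom map and the diagonal make the fibrewise chains of $\Lambda$ into a Poincar\'e object $\sigma(\Lambda)$. A normal cobordism $W$ gives a path $\sigma(W)$. In degree one, $r\sigma$ is Ranicki's quadratic kernel \cite{Ra1}. So if the ends of $W$ map to $M$ by simple homotopy equivalences, then $r\sigma(W)$ is a loop which represents the surgery obstruction of $W$.

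\smallskip\noindent(V3) \emph{Assembly.} Let $V$ be a normal manifold or cobordism, and let $\mathcal E$ be a local system on $V$ of Poincar\'e objects over a point. Tensoring gives $\sigma(V;\mathcal E)$. Since $\Z$ has trivial Whitehead group, equivalences of coefficients induce simple equivalences. The construction factors through the assembly map on $M^\nu\wedge L^t(\Z)$. Hence, for a cobordism $V$, the homotopy class of the path $\sigma(V;\mathcal E)$ depends only on the normal bordism class, relative to the boundary, of $V\to M\times\Omega^\infty L^t(\Z)$.

\subsection{Split manifolds}
From now on $d$ is even. We let $C_2$ act on $\R^{2d}=\R^d\oplus\R^d$ by $(v,u)\mapsto(v,-u)$. Equivalently, it exchanges $w=v+u$ and $w'=v-u$.

\begin{Definition}
A \emph{split manifold} over $M$ is a compact $(n+2d)$-manifold $N$ equipped with:
\begin{itemize}
\item a smooth involution $\tau$ and an invariant map $p\colon N\to M$;
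\item an equivariant isomorphism $TN\oplus\R^a\cong p^*TM\oplus\R^{2d}\oplus\R^a$, for some $a$;
\item a decomposition $\pa N=\pa_-N\cup\pa_+N$ into codimension zero submanifolds with common boundary, which are exchanged by $\tau$.
\end{itemize}
In a \emph{split cobordism}, the part of the boundary outside the two ends is decomposed in this way.
\end{Definition}

Let $C$ be the fibrewise chains of $(N,\pa_-N)$ over $M$, shifted down by $d$. The Pontryagin--Thom construction gives an equivariant stable map from $S^{\R^{2d}}$ to the Thom spectrum of $\nu$ over $(N,\pa N)$. The map $z\mapsto(z,\tau z)$ intertwines $\tau$ with the exchange of factors, and it takes $\pa N$ into $\pa_-N\times N\cup N\times\pa_-N$. The composite of these two maps is a genuine $C_2$-fixed point of $\int C\otimes C$, that is, a point of \eqref{eq:visible}. It is Poincar\'e, with simple duality map, by Poincar\'e--Lefschetz duality for the triad $(N;\pa_-N,\pa_+N)$. We denote this object by $\sigma(N)$. In the same way split cobordisms give paths, and cobordisms of these give homotopies.

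We will use three examples.
\begin{itemize}
\item The \emph{thickening} of a normal manifold $\Lambda$ is $\Lambda\times D^{2d}$, with $\pa_-=\{\langle v,u\rangle\le0\}$. Its Poincar\'e object is $\sigma(\Lambda)$.
\item A family $\Delta$ of odd homogeneous functions over a normal manifold or cobordism $V$ gives $N(\Delta)=V\times D^{2d}$, with $\pa_-=\{\Delta\le0\}$.
\item Given split manifolds over $M$ and over a point, their product as triads, with corners rounded, is split. Its Poincar\'e object is the tensor product, and $N(\Delta\oplus\Delta')=N(\Delta)\times N(\Delta')$.
\end{itemize}
Multiplying by a thickened point does not change $\sigma$. We do this without comment to match values of $d$.

For a finite spectrum $Y$ with dual $Y^\vee$, the object $\End Y=Y\wedge Y^\vee$ has a canonical Poincar\'e structure. It is given by the equivariant smash square of $\bS\to Y\wedge Y^\vee$, and its bilinear form is $\operatorname{tr}(ab)$. We use the same notation for its chain complex.

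\begin{Lemma}\label{lem:double}
For a family $g$ of homogeneous functions over $V$, we have $\sigma(N(Dg))=\sigma(V;\End Y(g))$.
\end{Lemma}

\begin{proof}
In the coordinates $(w,w')$, the fibre of $N(Dg)$ is the product of the triads defined by $g$ and by $-g$. So the fibre of $N/\pa_-N$ is $Y(g)\wedge Y(-g)=\Sigma^d\End Y(g)$. After reordering factors, the map $(w,w')\mapsto((w,w'),(w',w))$ is the equivariant smash square of \eqref{eq:dual}.
\end{proof}

The assignment $Y\mapsto\End Y$ extends to a map of spectra $\End\colon K(\bS)\to L^t(\Z)$, see Lemma \ref{lem:End}. The following is the key result.

\begin{Theorem}\label{thm:end}
For every finite complex $B$, the composite $\Wh\to K(\bS)\to L^t(\Z)$ induces the zero map
\[
[B,\HH]\longrightarrow[B,\Omega^{\infty+1}L^t(\Z)].
\]
\end{Theorem}

\subsection{Localization}
Let $N$ be a split manifold or cobordism. The normal bundle of its fixed set is trivialized, of rank $d$. Call a smooth function $\Delta\colon N\to\R$ with $\Delta\circ\tau=-\Delta$ \emph{admissible} if:
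\begin{itemize}
\item zero is a regular value of $\Delta$ on $\pa_-N\cup\pa_+N$, and $\pa_-N$ is the part where $\Delta\le0$;
\item the normal derivative of $\Delta$ along the fixed set is transverse to zero, with zero set $\Lambda$;
\item zero is a regular value of $\Delta$ on $N-\Lambda$.
\end{itemize}
For a cobordism we ask the same on the ends. Such functions exist by transversality, since $\tau$ acts freely off the fixed set. Admissible functions on the ends of a cobordism extend.

\begin{Lemma}\label{lem:loc}
If $N$ is a split manifold and $\Delta$ is admissible, then $\Lambda$ is a normal manifold, and there is a split cobordism $S(N,\Delta)$ from its thickening to $N$. If $N$ is a split cobordism with ends $N_0$ and $N_1$, then $\Lambda$ is a normal cobordism, and there is a homotopy of paths
\[
\sigma(\Lambda)\simeq\sigma(S(N_0,\Delta))\cdot\sigma(N)\cdot\sigma(S(N_1,\Delta))^{-1}.
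\]
\end{Lemma}

\begin{proof}
Let $u\in\R^d$ be the coordinate normal to the fixed set. Since $\Delta$ is odd, we can write $\Delta=\langle v,u\rangle$ with $v$ an invariant $\R^d$-valued function. Along the fixed set, $v$ is the normal derivative. So $(v,u)$ are normal coordinates for $\Lambda$. They make $\Lambda$ a normal manifold and identify a neighbourhood $U$ with its thickening.

Let $S(N,\Delta)=N\times[0,1]$, with ends $U\times\{0\}$ and $N\times\{1\}$. Decompose the rest of the boundary according to the sign of $\Delta$. Admissibility makes this a split cobordism. When $N$ is a cobordism, the same construction gives a cobordism of cobordisms, and hence the homotopy.
\end{proof}

The next lemma is where we use that $L$ is embedded.

\begin{Lemma}\label{lem:nochords}
Let $\Delta_L$ be as in Proposition \ref{prop:untwist}. For large $R$, let $N_L$ be the product of $M$ with the ball of radius $R$, split by the sign of $\Delta_L$. Then $N_L$ is isotopic to $N(\Delta_{x,0})$, the function $\Delta_L$ is admissible with $\Lambda=L$, and $\sigma(S(N_L,\Delta_L))$ is an algebraic $s$-cobordism.
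\end{Lemma}

\begin{proof}
As $R\to\infty$, the functions $z\mapsto R^{-2}\Delta_L(x,Rz)$ converge to $\Delta_{x,0}$ in the fibrewise $C^1$-norm. This gives the first two claims.

Along the sphere of radius $R$, consider the fibrewise vector field
\[
-\nabla^{\mathrm{tan}}\Delta_L-R^{-2}\Delta_L\,z .
\]
It points out of $N_L$ exactly where $\Delta_L<0$. The derivative of $\Delta_L$ along it is $-|\nabla^{\mathrm{tan}}\Delta_L|^2-2R^{-2}\Delta_L^2+O(R)$, which is negative for large $R$. Near $U$, the field $-\nabla\langle v,u\rangle$ points out of $U$ exactly where $\Delta_L<0$. There are no critical points outside $U$, so these fields extend over $N_L-\operatorname{int}U$ to a field which strictly decreases $\Delta_L$.

Every trajectory starting in $A=\{\Delta_L\le0\}-\operatorname{int}U$ stays in $A$ until it leaves through $\pa_-N_L$, which it does in finite time. Thus $A$ is a collar on $\pa_-N_L$. The negative boundary of $S(N_L,\Delta_L)$ is $\pa_-N_L\times[0,1]\cup A\times\{0\}$. Hence the inclusion of the end $N_L$ is a simple equivalence of pairs. By duality, so is the inclusion of the other end.
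\end{proof}

\section{Constructing an $s$-cobordism}\label{sec:scob}

\subsection{Removing the $h$-cobordism bundle}
Let $g_h$ be as in Proposition \ref{prop:untwist}, and let $g_0$ be a constant quadratic form of the same even index. We are given an equivalence $Y(g_h)\simeq Y(g_0)$ over $M$. By Lemma \ref{lem:double} it identifies $\sigma(N(Dg_h))$ with $\sigma(N(Dg_0))$, and similarly after adding $b_j$.

\begin{Lemma}\label{lem:plus}
For all large $j$ there are a normal cobordism $V_j$ from $M$ to $M$ and a family $g^j$ of homogeneous functions over $V_j$ with the following properties. On the ends, $g^j$ is a stabilization of $g_h\oplus b_j$ and of $g_0\oplus b_j$ respectively. Under the identification above, the loop $\sigma(N(Dg^j))$ is null-homotopic.
\end{Lemma}

\begin{proof}
The family $g_h\oplus b_j$ is a map $M\to\PP_j$ with a null-homotopy of its image in $BGL_j(\bS)$. By Theorem \ref{thm:wald} it defines a class $h_j\in[M,\HH]$.

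The group $[M,\Omega^{\infty+1}K(\bS)]$ is finitely generated \cite{Dw}, and it is the colimit of the groups $[M,\Omega BGL_j(\bS)^+]$. So it is a quotient of each of the latter once $j$ is large. For such $j$, the image of $h_j$ under $\Wh\to K(\bS)$ lifts to a map $y_j\colon M\to\Omega BGL_j(\bS)^+$.

Let $\PP_j^+$ be the fibre of $BGL_j(\bS)^+\to\Omega^\infty\Wh$. Since $y_j$ maps to $h_j$, there is a homotopy $M\times[0,1]\to\PP_j^+$ from $g_h\oplus b_j$ to $g_0\oplus b_j$ which covers the loop $y_j$, up to its direction. The map $\PP_j\to\PP_j^+$ is acyclic. Its pull-back $\widetilde V\to M\times[0,1]$ is therefore acyclic, and it has sections over the two ends. Acyclic maps induce isomorphisms on normal bordism. Hence there is a normal cobordism $V_j\to\widetilde V$ between these sections which is bordant to $M\times[0,1]$, over $M\times[0,1]$ and relative to the boundary. Let $g^j$ be the family given by $V_j\to\widetilde V\to\PP_j$.

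By Lemma \ref{lem:double}, our loop is $\sigma(V_j;\End Y(g^j))$. The map $V_j\to\Omega^\infty L^t(\Z)$ given by the coefficients factors through $M\times[0,1]$, where it is $\End\circ y_j$. By Theorem \ref{thm:end}, this is homotopic to a constant relative to the ends. The lemma follows from (V3).
\end{proof}

\begin{Proposition}\label{prop:cob}
There is a split cobordism from $N(Dg_h)$ to $N(Dg_0)$ whose path in $\mathbf L(M)$ is homotopic, relative to its ends, to an algebraic $s$-cobordism.
\end{Proposition}

\begin{proof}
Choose $k$ such that Lemma \ref{lem:plus} holds for $j=k$ and $j=k+1$. By Lemma \ref{lem:loc}, the split manifold $N(Db_j)$ over a point is cobordant to a thickened finite set. The signed count of this set is the degree $j$ of $\nabla b_j$. So there is a split cobordism $\mathcal D$ from a thickened point to $N(Db_{k+1})\sqcup-N(Db_k)$, where the sign denotes the opposite framing. Concatenate the three cobordisms
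\[
N(Dg_h)\times\mathcal D,\qquad N(Dg^{k+1})\sqcup-N(Dg^k),\qquad\text{the reverse of }N(Dg_0)\times\mathcal D .
\]
Under the identification $Y(g_h)\simeq Y(g_0)$, the first and third give mutually inverse paths, and the second gives a null-homotopic loop. The total path is therefore homotopic to the simple equivalence induced by this identification.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Lemma \ref{lem:nochords} and the family $\Delta_{x,t}$ give a split cobordism from $N_L$ to $N(Dg_h)$. It is a bundle over $M\times[0,1]$, hence a product, and so it gives an algebraic $s$-cobordism. Concatenate it with the cobordism of Proposition \ref{prop:cob}, and call the result $\mathcal N$.

Choose an admissible function on $\mathcal N$ that equals $\Delta_L$ and $Dg_0$ on the ends. By Lemma \ref{lem:loc} it cuts out a normal cobordism $W$ from $\pi\colon L\to M$ to the identity of $M$. In particular $W$ has degree one, and
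\[
\sigma(W)\simeq\sigma(S(N_L,\Delta_L))\cdot\sigma(\mathcal N)\cdot\sigma(S(N(Dg_0),Dg_0))^{-1}.
\]
The outer factors are algebraic $s$-cobordisms, by Lemma \ref{lem:nochords} applied to $L$ and to the zero section. The middle factor is homotopic to one. So $\sigma(W)$ is homotopic to an algebraic $s$-cobordism ending at $\sigma(M)$. The reduction $r$ takes such a path to a path of simply acyclic complexes, which represents zero in $L^s_{n+1}(\Z[\pi_1M])$.

By (V2), the surgery obstruction of $W\to M\times[0,1]$ vanishes. Since $n\ge5$, surgery on the interior of $W$ turns it into an $s$-cobordism mapping to $M\times[0,1]$ \cite{Wall}. The $s$-cobordism theorem now gives a diffeomorphism $L\to M$ homotopic to $\pi$. \qed

\appendix
\section{Algebraic $K$-theory of the sphere spectrum}\label{app}

We prove Theorem \ref{thm:split} in Section \ref{app:split} and Theorem \ref{thm:end} in Sections \ref{app:red} and \ref{app:van}. Spaces and spectra are completed at a prime $p$, which is $2$ unless stated otherwise. Cohomology has coefficients in $\F_2$ unless stated otherwise.

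\subsection{Recollections}
Let $\CP^\infty_{-1}$ be the Thom spectrum of minus the Hopf line bundle. It is the fibre of the circle transfer $\CP^\infty_+\to\bS^{-1}$, which is $\eta$ on the bottom cell. Its homotopy groups in degrees $-2,-1,0,1$ are $\Z,0,\Z,0$. Put $Z=\tau_{\ge0}\CP^\infty_{-1}$, so that there is a cofibre sequence
\begin{equation}\label{eq:Z}
Z\longrightarrow\CP^\infty_{-1}\xrightarrow{\ \iota\ }\Sigma^{-2}H\Z .
\end{equation}
We use the following results.

\smallskip\noindent(K1) For every $p$, the cyclotomic trace identifies the cofibre of the unit $\bS\to K(\bS_p)$ with $\Sigma Z$ \cite{BHM,Du,HM}.

\smallskip\noindent(K2) For every $p$, the map $K(\R)\to K(\C)$ is the complexification $ko\to ku$ \cite{Su}.

\smallskip\noindent(K3) The spectrum $\Wh$ is $2$-connected, and at $p=2$ the map $\hw$ is an isomorphism on $\pi_m$ for $m\le7$ \cite{Ro}. For $m\ge3$, the composite $\pi_m(BG)\to K_m(\bS)\to\pi_m(\bS)$ is multiplication by $\eta$ \cite{BW}.

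\smallskip\noindent(K4) Let $P$ be an elementary abelian $2$-group. The Segal conjecture holds for $P$ \cite{AGM,MSZ}. In particular $A(P)=\pi^0(BP)$ is the free $\Z_2$-module on the orbits $[P/H]$. Likewise $[BP_+,\CP^\infty_+]$ is free on the pairs $(H,\chi)$ with $\chi\colon H\to S^1$. Here $(H,\chi)$ denotes the transfer to $BH$ followed by $B\chi$.

\smallskip\noindent(K5) There are splittings $SG\simeq J\times\Cok$ and $G/O\simeq BSO\times\Cok$, which are compatible on the second factor \cite[Chapter V]{May}. Here $\Cok$ is the fibre of an infinite loop map $SG\to J$, and the unit $SG\to BO$ factors through a fibration $J\to BO$ with fibre $Spin$. The space $\Cok$ is acyclic for real and complex $K$-theory \cite{HS}. In particular, maps from $\Cok$ to $J$ or $BO$ are null.

\subsection{The endomorphism map}\label{app:end}
For a commutative ring spectrum $R$, let $L^q(R)\to L^t(R)\to L^s(R)$ be the $L$-theory spectra of perfect $R$-modules with the quadratic, Tate and symmetric structures \cite{CDH1}. The Tate structure is defined as in \eqref{eq:visible}, with $M$ a point. Let $\widehat L(R)$ be the equalizer of the two projections
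\[
R^{hC_2}\times_{R^{tC_2}}R\rightrightarrows R .
\]
Pushing a structure forward along $\lambda^*\colon C\to R$ gives a natural map $L^t(R)\to\widehat L(R)$. For discrete $R$ its fibre is $L^q(R)$. This is Weiss's identification of normal $L$-groups with twisted $Q$-groups \cite{We}, \cite[Section 2]{Ra2}; see \cite{WW3} for $R=\bS$.

The degree is the projection $\widehat L(R)\to R$. Its fibre is $R\otimes\RP^\infty_{-1}$, where $\RP^\infty_{-1}$ is the fibre of the transfer $\RP^\infty_+\to\bS$. Let $\Xi\colon L^s(R)\to K(R)^{tC_2}$ be the multiplicative map of Weiss and Williams \cite{WW2,CDH2}.

\begin{Lemma}\label{lem:End}
There are maps of spectra $\End\colon K(R)\to L^s(R)$, natural in $R$, which send an object $Y$ to $Y\otimes Y^\vee$ with its canonical form. For $R=\bS$ and $R=\bS_p$ they lift compatibly to $L^t(R)$. The composite $\Xi\circ\End$ is naturally homotopic to
\begin{equation}\label{eq:frob}
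K(R)\longrightarrow(K(R)\otimes K(R))^{tC_2}\longrightarrow K(R)^{tC_2},
\end{equation}
where the first map is the Tate diagonal and the second is induced by $(Y,Y')\mapsto Y\otimes Y'^\vee$.
\end{Lemma}

\begin{proof}
For a stable $\infty$-category $\mathcal C$, give $\mathcal C\otimes\mathcal C^{op}$ the Poincar\'e structure with duality $Y\boxtimes Y'\mapsto Y'\boxtimes Y$, linear part $\hom(Y,Y')$, and structure map the Tate diagonal. Suppose $\mathcal C$ has a semiorthogonal decomposition into $\mathcal A$ and $\mathcal B$ with $\hom(\mathcal B,\mathcal A)=0$. Then $\mathcal B\otimes\mathcal A^{op}$ is isotropic, with homology $(\mathcal A\otimes\mathcal A^{op})\times(\mathcal B\otimes\mathcal B^{op})$. By the isotropic decomposition theorem \cite{CDH2}, the functors $L(\mathcal C\otimes\mathcal C^{op})$ and $K(\mathcal C\otimes\mathcal C^{op})^{tC_2}$ of $\mathcal C$ are additive.

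A natural transformation from $K$ to an additive functor is the same as a point in the value of that functor on finite spectra \cite{BGT,HLS}. The unit form thus gives $K(\mathcal C)\to L(\mathcal C\otimes\mathcal C^{op})$, and by naturality this sends $Y$ to $Y\boxtimes Y$. Its composite with $\Xi$ and the analogue of \eqref{eq:frob} both correspond to the unit, so they agree.

Now take $\mathcal C$ to be perfect $R$-modules and apply the duality preserving functor $Y\boxtimes Y'\mapsto Y\otimes_RY'^\vee$. For $R=\bS$ this is an equivalence onto the Tate structure. For $R=\bS_p$ it is also compatible with linear parts, because $R\otimes R\to R$ is a $p$-adic equivalence and $R^{tC_2}$ is $p$-complete.
\end{proof}

For $R=\bS$ or $\bS_p$, define $\dim\colon K(R)\to R$ as the degree of $\End$. On objects it is the categorical dimension. So on infinite loop spaces it is the Dennis trace, and in particular it is multiplicative on homotopy groups. Let $\Wh_p$ be its fibre for $R=\bS_p$. By (K1), $\Wh_p\simeq\Sigma Z$.

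\begin{Lemma}\label{lem:eta}
For every $p$, the linearization $\Wh\to K(\R)=ko$ is of the form $\eta\cdot\epsilon$ for some $\epsilon\colon\Sigma^{-1}\Wh\to ko$. In particular it is null for odd $p$.
\end{Lemma}

\begin{proof}
Choose an embedding of rings $\Z_p\subset\C$. It shows that $\Wh\to K(\C)=ku$ factors through $\Wh_p$. The spectrum $H\Z$ has trivial $p$-adic $K$-theory, and $\CP^\infty_{-1}$ has only even cells. Hence
\[
[\Wh_p,ku]=[\Sigma Z,KU]=[\Sigma\CP^\infty_{-1},KU]=0 .
\]
Now use the cofibre sequence $\Sigma ko\xrightarrow{\eta}ko\to ku$.
\end{proof}

\subsection{A logarithm on Burnside rings}
Let $P$ be an elementary abelian $2$-group. An automorphism $u$ of a local system of perfect $\bS_2$-modules on $BP$ has a class $[u]\in K(\bS_2)^{-1}(BP)$. Let $z(u)\in[BP_+,\CP^\infty_+]$ be its image under
\[
K(\bS_2)\to\Sigma Z\to\Sigma\CP^\infty_+ .
\]
Let $\ell(u)\in A(P)$ be the further image under the collapse $\CP^\infty_+\to\bS$. We also write $\ell$ for the induced map $\HH\to Q_0S^0$. These constructions commute with restriction, inflation and induction. They are analogues of the logarithm of Oliver and Taylor \cite{Ol}.

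We apply them to units of $A(P)$, acting on $\bS_2$, and to units of $\Z_2[P]$, acting on $\bS_2[P]$. Both unit groups are finitely generated $\Z_2$-modules. So on each of them $z(u)=z'(\log u)$ and $\ell(u)=\ell'(\log u)$, for $\Q_2$-linear maps $z'$ and $\ell'$.

For $P=1$, the group $\Z_2^\times/\pm1$ maps isomorphically to $\pi_0(Z)$, which has index two in $\pi_0(\CP^\infty_+)$. Since $\log5$ is four times a unit, we may rescale $z$ by a unit so that $z'(1)=\frac12(1,1)$.

\begin{Lemma}\label{lem:log}
There are $\beta,\gamma\in\Q_2$ with $\beta+\gamma=1$ such that, for every $P$, of rank $s$,
\[
z'([P/1])=(1-2^{s-1})\,(1,1)+\sum_{|H|=2}\bigl(\gamma\,(H,\chi_H)+\beta\,(H,1)\bigr).
\]
Here $\chi_H$ is the nontrivial character of $H$.
\end{Lemma}

\begin{proof}
The element $[P/1]$ is the composite $\bS_2\to\bS_2[P]\to\bS_2$ of the transfer and the augmentation. The opposite composite is $\sum_{t\in P}t$. In $K_1$ we have $[1+ab]=[1+ba]$, so
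\[
z'([P/1])=\sum_{t\in P}z'(t).
\]
Each term is induced from the subgroup generated by $t$. The term $t=1$ is $\frac12(1,1)$. For the generator $t$ of $C_2$, write $z'(t)=\alpha(1,1)+\beta(C_2,1)+\gamma(C_2,\chi)$. The trace of $t$ on $\Z_2[C_2]$ is zero, so restriction to the trivial group gives $2\alpha+\beta+\gamma=0$. It remains to show that $\beta+\gamma=1$.

The formulas so far show that $\ell'$ acts on the augmentation ideal of $A(C_2)$ by the scalar $\frac12(1-\beta-\gamma)$. By (K5), $K^0(G/O)=K^0(BSO)$, which is detected by the Chern character. The space $Q_0S^0$ is rationally trivial. So the composite
\[
G/O\xrightarrow{\hw}\HH\xrightarrow{\ell}Q_0S^0\to BU
\]
is null. Since $A(C_2)$ injects into $K^0(BC_2)$, it follows that $\ell$ vanishes on $[BC_2,SG]$. This is the group of units of augmentation one, so the scalar is zero.
\end{proof}

\subsection{Proof of Theorem \ref{thm:split}}\label{app:split}

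\begin{Lemma}\label{lem:cok}
The composite $\varphi\colon\Cok\to G/O\xrightarrow{\hw}\HH\xrightarrow{1+\ell}SG\to\Cok$ is an equivalence.
\end{Lemma}

\begin{proof}
The cohomology of $Q_0S^0$ is that of the infinite symmetric group, so it is detected by maps from spaces $BP$ \cite{Qu}. The same holds for the retract $\Cok$. Suppose that $\varphi$ is surjective on $S=[BP,\Cok]$ for every $P$. Then $\varphi^*$ is injective on cohomology, hence bijective, and the lemma follows. So fix $P$, of rank $s$.

Let $\mathfrak n\subset A(P)$ be the ideal of elements that restrict to zero on all cyclic subgroups. Then $1+\mathfrak n$ is the kernel of $[BP,SG]\to[BP,BO]$. The group $[BP,Spin]$ is finite. So by (K5), $S$ is a compact open subgroup of $1+\mathfrak n$, and $\varphi$ acts on it by $u\mapsto1+\ell'(\log u)$.

The group $S$ is torsion free. Indeed, a torsion unit has all its marks equal to $\pm1$, so it is a unit of the uncompleted Burnside ring. Those units are generated by $-1$ and the elements $1-[P/H]$ with $H$ of index two \cite{Mat}. These come from $[BP,O]$ and die in $[BP,G/O]$, whereas $S$ injects into $[BP,G/O]$.

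Next, inflate the formula of Lemma \ref{lem:log} from a quotient $P/H$ of rank $t$. This gives
\[
\ell'([P/H])=(1-2^{t-1})[P/H]+\sum_{[H':H]=2}[P/H'] .
\]
So $\ell'$ has the eigenvalue $\frac12$ once and the eigenvalue $0$ with multiplicity $2^s-1$, and all its other eigenvalues are odd integers. The quotient $A(P)/\mathfrak n$ has rank $2^s$. It embeds in the product of the Burnside rings of the cyclic subgroups, where only $\frac12$ and $0$ occur. Hence all eigenvalues of $\ell'$ on $\mathfrak n\otimes\Q$ are odd.

It follows that $\varphi\colon S\to S$ is injective and that its Jacobian determinant is everywhere a $2$-adic unit. So $\varphi$ preserves Haar measure. Its image is compact and of full measure, and is therefore all of $S$.
\end{proof}

\begin{Lemma}\label{lem:bso}
The composite $\psi\colon BSO\to G/O\xrightarrow{\hw}\HH\xrightarrow{\epsilon}BO$ is an isomorphism on $\pi_m$ for $m\ge8$.
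\end{Lemma}

\begin{proof}
Let $k\ge1$, and let $\mu\in\pi_{8k+1}(G)$ be Adams's element, for which $\eta\mu$ is non-zero in $\pi_{8k+2}(ko)$. Let $x\in K_{8k+2}(\bS)$ be its image. Then $\hw(\mu)=x-\dim x=x-\eta\mu$, by (K3). The class $x$ dies in $K(\R)$, since the Picard space of the discrete ring $\R$ has no higher homotopy. By Lemma \ref{lem:eta}, $\eta\cdot\epsilon(\hw(\mu))\ne0$.

The map $\epsilon\circ\hw$ is null on $\Cok$, so $\psi$ is non-zero on $\pi_{8k+1}$. Let $b$ generate $\pi_{8k}(BSO)$. The next three non-zero homotopy groups are generated by $b\eta$, by $b\eta^2$, and by any element of the Toda bracket $\langle b\eta^2,\eta,2\rangle$. By naturality, $\psi$ is an isomorphism on all four groups.
\end{proof}

Let $\rho\colon\HH\to BO\times\Cok$ have as its components $\epsilon$ and the projection of $1+\ell$. On homotopy groups $\rho\circ\hw$ is triangular. By the two lemmas it is an isomorphism in degrees $m\ge8$. By (K3), $\hw$ is itself an isomorphism in lower degrees. So we may take $F$ to be the $7$-connected cover of the fibre of $\rho$. \qed

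\subsection{Reduction to classes on $Z$}\label{app:red}
We turn to Theorem \ref{thm:end}. The group $[B,\Omega^{\infty+1}L^t(\Z)]$ is finitely generated, so we may work at one prime at a time.

For odd $p$, the symmetric form and the degree identify $L^t(\Z)$ with $L^s(\R)\times H\Z$. The degree vanishes on $\Wh$ by definition. The first component factors through $K(\R)$, so it vanishes by Lemma \ref{lem:eta}. From now on $p=2$.

\begin{Lemma}\label{lem:lift}
There are compatible lifts $\phi\colon\Wh\to L^q(\Z)$ and $\phi_2\colon\Wh_2\to L^q(\Z_2)$ of $\End$.
\end{Lemma}

\begin{proof}
We need a null-homotopy of $\Wh_2\to\widehat L(\Z_2)\simeq\widehat L(\Z)$. Since the degree vanishes, this map factors through $\RP^\infty_{-1}\to\Z\otimes\RP^\infty_{-1}$. The target is a sum of shifts of $H\F_2$. The cohomology of $\RP^\infty_{-1}$ is generated over the Steenrod algebra by its class of degree $-1$. So our map factors through $\Sigma^{-1}H\F_2$, and it is null because $\Wh_2$ is connective.
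\end{proof}

Modules over $L^s(\Z)$ are $2$-locally modules over $H\Z$, by way of $MSO$ \cite{TW}. So they are products of Eilenberg--Mac Lane spectra, and $\eta$ acts on them by zero. In particular $L^q(\Z)$ is the product of the spectra $\Sigma^{4i}H\Z_2$ and $\Sigma^{4i+2}H\F_2$. We choose the projections to the latter, the \emph{Arf classes}, to factor through $L^q(\F_2)$. The projections to the former, the \emph{signature classes}, are chosen in the next proof. The idea is that the signature modulo $8$ is visible in $K$-groups of degree at most two; compare \cite{HKR} for the signature modulo $4$.

\begin{Lemma}\label{lem:sign}
For a suitable choice of signature classes, their pull-backs under $\phi$ come from $H^{4i}(\Wh_2;\Z_2)$.
\end{Lemma}

\begin{proof}
Put $T=(\tau_{\le2}K(\Z_2))^{tC_2}$. The equivalence $\tau_{\le2}K(\Z)\simeq\tau_{\le2}K(\R)$ gives a map $K(\R)^{tC_2}\to T$. Hence $\Xi$ gives a map of $L^s(\Z)$-modules
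\[
L^q(\Z)\longrightarrow\Pi=K(\R)^{tC_2}\times_TL^q(\Z_2).
\]
By \cite{BKSO}, the signature identifies $\pi_{4i}K(\R)^{tC_2}$ with $\Z_2$. We claim that $\pi_{4i}\Pi$ maps into $8\Z_2$. By periodicity we may take $i=0$.

The group $K_2(\Z_2)=\Z/2$ is generated by $\eta^2$. So there is an equivariant cofibre sequence
\[
\tau_{\le2}\bS\to\tau_{\le2}K(\Z_2)\to\Sigma H(\Z_2^\times/\pm1),
\]
where $C_2$ acts on the last term by inversion. The Tate construction of the last term has $\pi_1=0$ and $\pi_0=\Z/2$. This $\Z/2$ records the determinant of a form up to signs and squares.

Suppose that $e\in\Z_2$ and $a\in L^q_0(\Z_2)=\Z/2$ have the same image in $\pi_0T$. The non-zero element of $L^q_0(\Z_2)$ is $x^2+xy+y^2$, whose determinant is $3$. Hence $a=0$, and so $e$ vanishes in $\pi_0(\tau_{\le2}\bS)^{tC_2}$. In that group $1$, $2$ and $4$ are non-zero, being detected by $1$, $\eta$ and $\eta^2$ \cite{MR}. So $8$ divides $e$, as claimed.

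Choose $H\Z$-module maps $\Pi\to\Sigma^{4i}H\Z_2$ that induce one eighth of the signature. Their composites with $L^q(\Z)\to\Pi$ are our signature classes.

We now analyse $\Wh\to\Pi$. Consider the equivariant pairing $\Wh_2\otimes\Wh_2\to\tau_{\le2}K(\Z_2)$ from \eqref{eq:frob}. Its source is $1$-connected and its target is $2$-truncated, so the space of such equivariant maps is discrete and detected on $\pi_2$. On $\pi_2$ it is zero, because $\dim$ is multiplicative and $\pi_2\Wh_2=\pi_1Z=0$. It therefore has a unique null-homotopy, and so does the corresponding pairing on $\Wh$. By Lemma \ref{lem:End}, these give compatible null-homotopies of the maps to $T$ from the two factors of $\Pi$. So $\Wh\to\Pi$ is the sum of two maps:
\[
\Wh\to\tau_{\ge2}K(\R)\to(\tau_{\ge3}K(\R))^{tC_2}\to\Pi,
\qquad
\Wh\to\Wh_2\to\operatorname{fib}\bigl(L^q(\Z_2)\to T\bigr)\to\Pi .
\]
In the first, the middle arrow is \eqref{eq:frob}, using that products of classes of degree at least two have degree at least three.

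Since $\Wh$ is $2$-connected, the map $\epsilon$ of Lemma \ref{lem:eta} lifts to $\tau_{\ge2}ko$. So $\Wh\to\tau_{\ge2}K(\R)$ is divisible by $\eta$. As $\eta$ acts by zero on $\Pi$, the first summand is null.
\end{proof}

The Arf classes come from $\Wh_2$ by their definition. Thus $\phi$ is given by classes pulled back from $H^{4i-1}(Z;\Z_2)$ and $H^{4i+1}(Z;\F_2)$. It remains to show that these classes vanish on every map $\Sigma^\infty B_+\to Z$ with $B$ a space.

\subsection{Vanishing on spaces}\label{app:van}
We follow the description of cohomology in \cite{Ro}. The cohomology of $\Sigma^{-2}H\Z$ has as a basis the classes $\Sq^I\iota$, with $I$ admissible and not ending in $1$. In $\CP^\infty_{-1}$ the classes $\Sq^{2k}\iota$ form a basis, and the other $\Sq^I\iota$ vanish. By \eqref{eq:Z}, $H^*(Z)$ has a basis of classes $\Psi_I$, of degree $|I|-3$, indexed by these other sequences.

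If $I=(a,I')$ and $\Psi_{I'}$ is one of these classes, then $\Psi_I=\Sq^a\Psi_{I'}$ and $a>|I'|-3$. So $\Psi_I$ vanishes on spaces. The only classes that can survive on spaces are therefore
\begin{equation}\label{eq:survive}
\Psi_{(a)}\ \text{ with $a$ odd},\qquad\Psi_{(a,b)}\ \text{ with $b\ge2$ even and }a\ge2b .
\end{equation}

\begin{Lemma}\label{lem:int}
Every class in $H^{4i-1}(Z;\Z_2)$ vanishes on spaces.
\end{Lemma}

\begin{proof}
We may assume $i\ge1$. The spectrum $\CP^\infty_{-1}$ has no cohomology in odd degrees. So this group embeds in $H^{4i+2}(H\Z;\Z_2)$, which has exponent two. Each of its elements is therefore the Bockstein of a mod $2$ class of even degree.

The classes of even degree in \eqref{eq:survive} have $a$ odd. For these, $\Sq^I\iota$ is $\Sq^1$ of a class, so it is the reduction of an integral class of odd degree. That integral class vanishes on $\CP^\infty_{-1}$, and so it gives an integral lift of $\Psi_I$. Hence the Bockstein of $\Psi_I$ is zero.
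\end{proof}

This disposes of the signature classes. The Arf classes have odd degree on $Z$. On spaces they are therefore linear combinations of the $\Psi_{(a,b)}$ with $a$ and $b$ both even. We determine the coefficients with one example.

Let $P=C_2\times C_2$ and let $u=1+[P/1]\in A(P)^\times$. Put
\[
\zeta=[u]-\dim[u]\in[BP_+,Z].
\]

\begin{Lemma}\label{lem:detect}
The classes $\zeta^*\Psi_{(a,b)}$, with $a$ and $b$ even and $a\ge2b\ge4$, are linearly independent.
\end{Lemma}

\begin{proof}
We compare $\zeta$ with the universal bundle of $2$-spheres. There is a cofibre sequence \cite{GMTW}
\[
MTSO(3)\to BSO(3)_+\to\CP^\infty_{-1}\to\Sigma MTSO(3).
\]
Its middle map lifts to $Z$. Let $\zeta_0$ be the restriction of this lift to the diagonal subgroup $P\subset SO(3)$.

\emph{The classes on $\zeta_0$.} The class $\iota$ extends over $\Sigma MTSO(3)$ as the Thom class $w_3^{-1}$. Writing $H^*(BP)=\F_2[x,y]$, we obtain
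\[
\zeta_0^*\Psi_{(a,b)}=\Sq^a\Sq^b(w_3^{-1}),\qquad w_3^{-1}=\frac1{xy(x+y)}=\frac1{xy^2}+\frac1{(x+y)y^2}.
\]
Now $\Sq^b(x^{-1}y^{-2})=\sum_{j+2k=b}x^{j-1}y^{2k-2}$. The terms with $j,k>0$ are polynomials of degree $b-3$, so $\Sq^a$ kills them. The two remaining terms give
\[
\Sq^a\Sq^b(x^{-1}y^{-2})\equiv x^{a-1}y^{b-2}\pmod{y^b}.
\]
Adding the same expression with $x+y$ in place of $x$, we find $\zeta_0^*\Psi_{(a,b)}\equiv x^{a-2}y^{b-1}$ modulo $y^b$. These classes are linearly independent.

\emph{Comparison in $\CP^\infty_+$.} The image of $\zeta_0$ in $[BP_+,\CP^\infty_+]$ is the transfer of the sphere bundle followed by its vertical tangent bundle. Counting orbits of cells in the octahedron shows that this is $\sum_{|H|=2}(H,\chi_H)-(1,1)$. On the other hand, $\log u=e\,[P/1]$, where $e=\frac14\log5$ is a unit. So by Lemma \ref{lem:log} the image of $\zeta$ is
\[
z(u)=e\Bigl(\gamma\sum(H,\chi_H)+\beta\sum(H,1)-(1,1)\Bigr).
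\]
In particular $\beta,\gamma\in\Z_2$.

The circle transfer of $z(u)$ vanishes. The transfers of $(H,\chi_H)$ and $(1,1)$ are free framed $P$-manifolds. The transfer of $(H,1)$ is $\eta[P/H]$, which is non-zero in the $H$-summand of the tom Dieck splitting. So $\beta$ is even and $\gamma$ is odd. Thus the image of $\zeta-\zeta_0$ is twice a combination of transfers from proper subgroups. Such transfers are zero in cohomology, so this image has Adams filtration at least two.

\emph{The classes on $\zeta-\zeta_0$.} Let $\mathrm{Cf}$ be the cofibre of this image $BP_+\to\CP^\infty_+$. Because the filtration is at least two, $H^*(\mathrm{Cf})$ splits as $H^*(\Sigma BP_+)\oplus H^*(\CP^\infty_+)$ over the Steenrod algebra. In particular it is an unstable module. Collapsing the bottom cell in \eqref{eq:Z} presents $Z$ as the fibre of $\CP^\infty_+\to\Sigma^{-2}(H\Z/\bS)$. So $\zeta-\zeta_0$ induces a map $\mathrm{Cf}\to\Sigma^{-2}(H\Z/\bS)$. The suspension of $(\zeta-\zeta_0)^*\Psi_{(a,b)}$ is $\Sq^a$ of the pull-back of the class $\Sq^b\iota$, which has degree $b-2<a$. It therefore vanishes, and $\zeta^*\Psi_{(a,b)}=\zeta_0^*\Psi_{(a,b)}$.
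\end{proof}

\begin{Lemma}\label{lem:arf}
The Arf classes vanish on $\zeta$.
\end{Lemma}

\begin{proof}
The unit $u$ and the class $\dim[u]$ lift to genuine $P$-equivariant stable homotopy. The geometric fixed points of $u$ at all non-trivial subgroups equal $1$. So $\dim[u]$ lies in the free summand $\pi_1^s(BP_+)=\Z/2\oplus P$ of the tom Dieck splitting. It is invariant under the automorphisms of $P$, so it is a multiple of $\eta[P/1]$.

The class $\eta[P/1]$ is the composite of $\eta$ and two double cover transfers, and each of these three maps is zero in cohomology. The spectrum $L^t(\F_2)$ is an iterated extension of three $H\F_2$-modules, namely $L^q(\F_2)$, $\F_2\otimes\RP^\infty_{-1}$ and $H\F_2$. Hence $\dim[u]$ maps to zero in $L^t(\F_2)$.

The image of $\phi_2(\zeta)$ in $L^t(\F_2)$ is therefore $\End[u]$, which is a loop of forms of rank one. Now apply the reduction $r$ of (V1), over $\F_2$. It kills this loop, and it is left inverse to the map from $L^q(\F_2)$. So $\phi_2(\zeta)$ vanishes in $L^q(\F_2)$.
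\end{proof}

By Lemmas \ref{lem:detect} and \ref{lem:arf}, all the coefficients of the $\Psi_{(a,b)}$ in the Arf classes are zero. So the Arf classes vanish on spaces. Together with Lemmas \ref{lem:sign} and \ref{lem:int}, this shows that $\phi$ is zero on $[B,\HH]$, which proves Theorem \ref{thm:end}. \qed

\end{document}
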